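\documentclass[10pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\def\A{{\mathbb A}}\def\C{{\mathbb C}}\def\R{{\mathbb R}}\def\Q{{\mathbb Q}}\def\Z{{\mathbb Z}}
\def\Qb{\overline{\mathbb Q}}\def\K{{\mathcal K}}\def\cL{{\mathcal L}}\def\cR{{\mathcal R}}\def\cI{{\mathcal I}}
\def\sA{{\mathsf A}}\def\sH{{\mathsf H}}\def\fa{{\mathfrak a}}\def\fm{{\mathfrak m}}
\def\GL{\operatorname{GL}}\def\U{\operatorname{U}}\def\Ind{\operatorname{Ind}}\def\ind{\operatorname{ind}}
\def\Hom{\operatorname{Hom}}\def\Res{\operatorname{Res}}\def\As{{\rm As}}\def\reg{\operatorname{reg}}\def\tr{\operatorname{tr}}
\def\itPi{\mathit{\Pi}}\def\1{\mathbf 1}

\title{Algebraicity of non-critical adjoint $L$-values for general linear groups}
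\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\itPi$ be a regular algebraic, conjugate self-dual cuspidal automorphic representation of $\GL_n$ over a CM field of degree $2d$. For an integer $k\geq 2$, the adjoint $L$-value $L(k,\itPi\times\itPi^\vee)$ is not critical. When the gaps in the infinity type of $\itPi$ exceed $2k$, Beilinson's conjecture expresses it by a determinant of regulators of size $nd$. We prove the predicted formula, up to an algebraic factor, for extensions of mixed Hodge structures which we construct in the cohomology of a unitary Shimura variety. The pure period in the formula is given by two critical Asai $L$-values.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\K$ be a CM field, $F$ its maximal totally real subfield, $d=[F:\Q]$, and $\Phi$ a CM-type of $\K$. Let $\itPi$ be a regular algebraic, conjugate self-dual cuspidal automorphic representation of $\GL_n(\A_\K)$ with $n\geq 2$. After twisting by a conjugate self-dual Hecke character, we may assume that for $v\in\Phi$ the component $\itPi_v$ is induced from characters
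\[
\chi_{v,i}(z)=(z/\overline z)^{a_{v,i}},\qquad a_{v,1}>\cdots>a_{v,n},\quad a_{v,i}\in\Z .
\]
All $L$-functions below are taken without archimedean factors. The adjoint $L$-function of $\itPi$ factors as
\[
L(s,\itPi\times\itPi^\vee)=L(s,\itPi,\As^+)\,L(s,\itPi,\As^-),
\]
and the second factor is the adjoint $L$-function of a descent to the quasi-split unitary group. Its value at $s=1$ is critical. Grobner, Harris and Lapid \cite{GHL} related this value to a Whittaker period, and Chen \cite{Chen} obtained its algebraicity in terms of Petersson norms from the Lapid--Mao formula.

In this paper we study the integers $k\geq2$. None of them is critical for $L(s,\itPi\times\itPi^\vee)$, so an algebraicity statement has to involve regulators. We fix $k\geq 2$ and assume throughout that
\begin{align}\label{E:gap}
a_{v,i}-a_{v,i+1}>2k\qquad(v\in\Phi,\ 1\leq i<n).
\end{align}
Then $L(s,\itPi\times\itPi^\vee)$ vanishes to order $r=nd$ at $s=1-k$, and Beilinson's conjecture \cite{Bei} calls for a determinant of size $r$.

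Let $Y$ be the Shimura variety of the quasi-split unitary group in $2nk$ variables attached to $\K/F$. We realize the adjoint motive of $\itPi$ in the part of the cohomology of $Y$ with Arthur parameter $\itPi\boxtimes[2k]$. This gives a pure Hodge structure $\sA$ of weight $0$ and rank $dn^2$ with coefficients in $\Qb\subset\C$ (\S\,\ref{SS:motive}). Its Hodge types are $(a_{v,i}-a_{v,l},\,a_{v,l}-a_{v,i})$. The space $\sA^{0,0}$ has a distinguished basis $\varepsilon_1,\dots,\varepsilon_r$, and it is the target of Beilinson's regulator on extensions of $\Qb(0)$ by $\sA(k)$. We write $x\sim y$ if $x\in\Qb^\times y$.

\begin{thm}\label{T:main}
Assume (\ref{E:gap}). The cohomology of $Y$ relative to its zero-dimensional cusps gives rise to extensions $\xi_1,\dots,\xi_r$ of $\Qb(0)$ by $\sA(k)$ such that, in the basis $\varepsilon_1,\dots,\varepsilon_r$,
\[
\det\bigl(\reg\xi_1,\dots,\reg\xi_r\bigr)\ \sim\ \pi^{d\,(3n(n+1)/2-kn^2)}\cdot\frac{L(k,\itPi\times\itPi^\vee)}{L(1,\itPi,\As^-)\,L(2,\itPi,\As^+)} .
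\]
In particular, the regulators of $\xi_1,\dots,\xi_r$ form a basis of $\sA^{0,0}$.
\end{thm}

The extensions are defined in \S\,\ref{SS:ext}. There is no condition at the finite places and no non-vanishing hypothesis. We use Mok's classification \cite{Mok}, whose present status is explained in \cite{AGIKMS}.

\begin{rmk}
This is the formula predicted by Beilinson and Deligne \cite{Del}. The Hodge types $(p,-p)$ with $p\neq0$ contribute the same period $c$ to both Asai motives. For $1\leq s\leq k$ the conjectures predict $L(s,\itPi,\As^\pm)\sim\pi^{sdn(n+1)/2}c$ when $\pm=(-1)^s$, which is the critical sign. For the other sign they predict $\pi^{sdn(n-1)/2}c\cdot\det(\reg)$. Hence $c$ cancels in the ratio above, and the powers of $\pi$ agree.
\end{rmk}

\begin{rmk}
The theorem is the existence part of Beilinson's conjecture, for mixed Hodge structures of geometric origin. We do not lift the $\xi_i$ to $K$-theory, and we prove no upper bound for the rank of motivic cohomology. We take $\sA$ as the definition of the adjoint motive. That its $\ell$-adic realization is the expected one is an instance of Kottwitz's description of intersection cohomology (see \cite{Mor} for $F=\Q$), which we neither use nor prove. We also do not compare $\sA$ with realizations of the same motive in other varieties.
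\end{rmk}

The analogue of Theorem \ref{T:main} for $n=1$ is Borel's theorem on $\zeta_\K(k)$ \cite{Bor}. For base changes of elliptic modular forms to imaginary quadratic fields, the $L$-value splits into factors of rank at most one. These are covered by Borel's theorem and by Beilinson's Rankin--Selberg method (see \cite{Bei}, \cite{BrC}). Few cases of higher rank are known outside the abelian ones; see \cite{ABH} for a recent one of rank two. We know of no earlier regulator formula at $k\geq2$ for general $\itPi$ with $n\geq3$.

The proof follows Borel's, with Speh representations in place of the trivial representation. Their cohomology is an exterior algebra with $r$ generators in each of the degrees $3,5,\dots$, besides the generators of degree one studied by Prasanna and Venkatesh \cite{PV}. In \S\,\ref{S:rational} we show that this structure is rational and compute the determinant of the generators of degree $2k-1$. To remove the Eisenstein cohomology we use many finite places at once, an idea taken from Borel--Yang \cite{BY} and Blasius--Franke--Grunewald \cite{BFG}. In \S\,\ref{S:arch} and \S\,\ref{S:mixed} we identify these generators with Chern--Simons transgressions at the cusps of $Y$. For the trivial representation of the symplectic group, extensions of this kind were found by Looijenga \cite{Loo17}. The use of boundary cohomology to construct mixed motives goes back to Harder \cite{Har}; see also \cite{DS} for Caspar's extensions on Hilbert modular varieties.

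\section{Residual representations}

\subsection{Basic setting}

Put $J=\Phi\times\{1,\dots,n\}$, so that $|J|=r$. Let
\[
G_m=\Res_{\K/\Q}\GL_{nm}\quad(1\leq m\leq 2k),\qquad U_m=\Res_{F/\Q}\U(nm,nm)\quad(1\leq m\leq k).
\]
We attach to them the real groups $G_m^\flat=\GL_m(\C)^J$ and $U_m^\flat=\U(m,m)^J$. Let $G$ be $G_m$ or $U_m$, and let $P_0$ be its standard parabolic subgroup with Levi subgroup $G_1^m$. Dividing block sizes by $n$ attaches to each parabolic subgroup $P=MN\supset P_0$ a parabolic subgroup $P^\flat=M^\flat N^\flat$ of $G^\flat$. We write $\Ind$ for normalized and $\ind$ for unnormalized induction.

For a $(\mathfrak g,K)$-module $X$ we put $C^\bullet(X)=C^\bullet(\mathfrak g,K;X\otimes E)$ and denote its cohomology by $H^\bullet(X)$. Here $K$ is maximal compact, and $E$ is the irreducible algebraic representation whose dual has the (generalized) infinitesimal character of $X$. For $G_m$ a twist by $|\det|^{1/2}$ may be needed for $E$ to exist. We suppress such twists, since integral powers of $|\det|$ affect none of the $\Qb$-structures below.

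We distinguish two $\Qb$-structures. A vector, cochain or class is \emph{algebraic} if it lies in a given $\Qb$-form of the underlying representation. A class is \emph{rational} if it lies in the $\Qb$-structure coming from topology.

The space of $K$-finite cusp forms in $\itPi$ has a $\Qb$-form, unique up to a scalar. Its contribution to cohomology is defined over $\Qb$, and the lowest non-zero group $H^\bullet(\itPi_\infty)$ is a line \cite{Clo}. We normalize the $\Qb$-form so that the algebraic classes of lowest degree are rational. This normalization is preserved by the involution $g\mapsto{}^t\overline g^{-1}$, which preserves $\itPi$.

We abbreviate $L(s)=L(s,\itPi\times\itPi^\vee)$ and $L^\pm(s)=L(s,\itPi,\As^\pm)$. Since the $a_{v,i}$ are integers, $L^+(s)$ has a simple pole at $s=1$, and $L^-(1)$ is finite and non-zero \cite[\S\,2.5]{Mok}. A subscript $*$ denotes the residue. All local components of $\itPi$ are tempered \cite{Car}.

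\subsection{Residues of Eisenstein series}

Let $\lambda=(\frac{m-1}2,\frac{m-3}2,\dots,\frac{1-m}2)$ if $G=G_m$, and $\lambda=(m-\frac12,\dots,\frac32,\frac12)$ if $G=U_m$. Put
\[
I^{\pm}=\Ind_{P_0(\A)}^{G(\A)}\bigl(\itPi|\det|^{\pm\lambda_1}\otimes\cdots\otimes\itPi|\det|^{\pm\lambda_m}\bigr).
\]
The singular hyperplanes of the Eisenstein series through $\lambda$ are those of the simple roots. The iterated residue along them is a map $\Res$ from $I^+$ onto an irreducible square-integrable representation (see \cite{MW89}, \cite{JLZ}). We denote this representation by $\sigma_m$ for $G_m$ and by $\cR_m$ for $U_m$. Thus $\sigma_m$ is a Speh representation, $\sigma_1=\itPi$, and $\cR_m$ has parameter $\itPi\boxtimes[2m]$.

The constant term of $\Res$ along $P_0$ is the residue of the long intertwining operator $I^+\to I^-$. It identifies $\sigma_m$ or $\cR_m$ with the Langlands subrepresentation of $I^-$. The $\Qb$-form of $\itPi$ induces $\Qb$-forms on $I^\pm$. We give $\sigma_m$ and $\cR_m$ the forms inherited from $I^-$, so that all constant term maps are algebraic.

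\begin{lemma}\label{L:residue}
For $G=G_m$ and $G=U_1$, the map $\rho(G)^{-1}\Res$ is algebraic, where
\[
\rho(G_m)=\pi^{dn^2m(m-1)/2}\frac{L_*(1)^{m-1}}{L(2)\cdots L(m)},\qquad
\rho(U_1)=\pi^{dn(n+1)/2}\frac{L_*^+(1)}{L^+(2)}.
\]
\end{lemma}

\begin{proof}
The local intertwining operators converge at $\lambda$. At a finite place they are values of rational families defined over $\Qb$, hence algebraic. The local $L$-values are non-zero algebraic numbers. The Gindikin--Karpelevich formula gives the factor $\prod_{a<b}L(s_a-s_b)/L(s_a-s_b+1)$ for $G_m$, and $L^+(2s)/L^+(2s+1)$ for $U_1$. Their residues account for the $L$-values in $\rho(G)$.

For $G_m$, the archimedean operator is a product of $dn^2m(m-1)/2$ operators for $\GL_2(\C)$. For $U_1$, it is a product of $dn(n-1)/2$ operators for $\GL_2(\C)$ and $dn$ for $\U(1,1)$. On algebraic vectors, the matrix entries of each factor are $\Qb$-linear combinations of convergent integrals
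\[
\int_\C\frac{|z|^{2a}\,dx\,dy}{(1+|z|^2)^{b}}\quad(a\in\Z_{\geq0},\ b\in\Q),\qquad
\int_\R\frac{(x+\sqrt{-1})^{a-1}}{(x-\sqrt{-1})^{a+1}}\,dx\quad(a\in\Z).
\]
These lie in $\pi\Qb$.
\end{proof}

\section{Archimedean computations}\label{S:arch}

By a \emph{module} for $G^\flat$ or $M^\flat$ we mean a Harish-Chandra module of finite length with the generalized infinitesimal character of the trivial representation $\1$.

\subsection{General linear groups}

For $G_m^\flat$, the ring $H^\bullet(\1)$ is the exterior algebra on classes $x_s^{(j)}$ of degree $2s-1$, where $1\leq s\leq m$ and $j\in J$. Here $x_s^{(j)}=\tr((h^{-1}dh)^{2s-1})$ on the $j$-th cone of positive hermitian matrices $h$. For $s\geq2$ let $\fa_s$ be the span of the $x_s^{(j)}$. Let $\fa_1$ consist of the sums $\sum c_jx_1^{(j)}$ with $\sum c_j=0$. Put
\[
\Lambda_m=\textstyle\bigwedge^\bullet(\fa_1\oplus\cdots\oplus\fa_m).
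\]
This is the cohomology relative to $K\R_+$, where $\R_+$ is the central group of positive scalars. Restriction to $G_l^\flat\times G_m^\flat$ is the ring homomorphism
\[
\Delta_{l,m}:x_s^{(j)}\longmapsto x_s^{(j)}\otimes1+1\otimes x_s^{(j)},
\]
with the convention that $x_s^{(j)}=0$ on $G_m^\flat$ for $s>m$. It maps $\Lambda_{l+m}$ to $\Lambda_l\otimes\Lambda_m$.

Regard $G_m^\flat$ as a Levi subgroup of $G_m(\R)$, and put $\cI_m(V)=\Ind(V\otimes\bigotimes_j\chi_j\circ\det)$. Then $\cI_m(\1)=\sigma_{m,\infty}$. Shapiro's lemma and Kostant's theorem \cite[III.3]{BW} give an isomorphism of $\delta$-functors, defined over $\Qb$,
\begin{align}\label{E:Kostant}
H^{b_m+\bullet}(\cI_m(V))\cong H^\bullet(V),\qquad b_m=dm^2n(n-1)/2 .
\end{align}
We use it to identify the cohomology of $\sigma_{m,\infty}$ relative to $K\R_+$ with $\Lambda_m$, compatibly with the algebraic structures.

\begin{prop}\label{P:GL}
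Let $l+m\leq2k$. Under (\ref{E:Kostant}) and Kostant's theorem, the constant term map
\[
\sigma_{l+m}\longrightarrow\Ind\bigl(\sigma_l|\det|^{-m/2}\otimes\sigma_m|\det|^{l/2}\bigr)
\]
induces a non-zero algebraic multiple of $\Delta_{l,m}$ on archimedean cohomology.
\end{prop}

\begin{proof}
For a module $V$ of $G_l^\flat\times G_m^\flat$, put
\[
X(V)=\cI_{l+m}(\ind V),\qquad X'(V)=\Ind\bigl((\cI_l\boxtimes\cI_m)(V)\otimes(|\det|^{-m/2}\boxtimes|\det|^{l/2})\bigr).
\]
Both are induced from the same representation of a Levi subgroup. At each place the blocks are ordered $(l,m,\dots,l,m)$ for $X$ and $(l,\dots,l,m,\dots,m)$ for $X'$. The standard intertwining integral $X(V)\to X'(V)$ moves blocks of size $m$ to the right of blocks of size $l$ with a different index $i$.

For $V=\1$, it is the restriction of a product of operators for $\GL_2(\C)$. These are attached to characters $(z/\overline z)^{a}(z\overline z)^u$ with $1\leq u\leq l+m-1$ and $a=a_{v,i}-a_{v,i'}$. They converge because $u>0$, and they are invertible because $u<|a|$ by (\ref{E:gap}). The $K$-finite matrix coefficients of an arbitrary module $V$ grow at most like a power of $\log\|g\|$. Hence the integral converges for every $V$. It defines a natural transformation $X\to X'$ which is an isomorphism for $V=\1$.

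By Kostant's theorem, $H^{b_{l+m}+\bullet}(X(V))$ and $H^{b_{l+m}+\bullet}(X'(V))$ are both identified with $H^\bullet(V)$. We obtain an endomorphism of the $\delta$-functor $H^\bullet$. This $\delta$-functor is universal. Indeed, embed $V$ in the generalized eigenspace for $Z(\mathfrak g)$ of an injective $(\mathfrak g,K)$-module; this eigenspace is injective and is a union of modules. The endomorphism is therefore determined in degree zero, where it is a non-zero scalar.

Finally, the target of the constant term map contains its Langlands subrepresentation once. So that map is proportional to $\cI_{l+m}(\1)\to X(\1)\to X'(\1)$, and the inclusion $\1\to\ind\1$ induces $\Delta_{l,m}$. The constant of proportionality is algebraic because both maps are.
\end{proof}

\subsection{Unitary groups}

Regard $U_m^\flat$ as the Levi subgroup of a $\theta$-stable parabolic subalgebra $\mathfrak q=\mathfrak l+\mathfrak u$ for $U_m(\R)$. Let $\cL$ be cohomological induction from $\mathfrak q$, normalized so that the infinitesimal character of the $j$-th factor is translated by $a_j$. By (\ref{E:gap}) we are in the good range. Hence $\cL$ is exact and fully faithful, preserves irreducibility, and twists the $j$-th part of a Langlands parameter by $\chi_j$ \cite[Chapters VIII, XI]{KV}. In particular $\cL(\1)=\cR_{m,\infty}$. Put
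\[
q_m=\dim(\mathfrak u\cap\mathfrak p)=dm^2n(n-1).
\]
Cochains have a Hodge type, namely their bidegree on the hermitian domain plus their Hodge type in $E$. Let $F^\bullet$ and $\overline F^\bullet$ be the two resulting filtrations.

\begin{lemma}\label{L:complex}
There is a quasi-isomorphism $C^\bullet(V)\to C^{q_m+\bullet}(\cL V)$, natural in the module $V$ and defined over $\Qb$. It shifts Hodge types by a fixed pair $(p_0,p_0')$. It commutes with multiplication by invariant forms, which act on the source through their restriction to $U_m^\flat$.
\end{lemma}

\begin{proof}
We refine the computation of \cite{VZ} to the level of complexes. By Poincar\'e duality of the complexes, it suffices to construct a map in the opposite direction for the contragredient data. Let $K^\flat=K\cap U_m^\flat$ and $S=\dim(\mathfrak u\cap\mathfrak k)$. Then $(\cL V)^\vee\otimes E^\vee=\Gamma^S(X)$, where $\Gamma^\bullet$ are the Zuckerman functors and
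\[
X=\Hom_{\mathfrak q}(U(\mathfrak g),V^\sharp)_{K^\flat}\otimes E^\vee,\qquad
V^\sharp\otimes(E^\vee/\mathfrak uE^\vee)\otimes\textstyle\bigwedge^{\rm top}\mathfrak u^*=V^\vee ,
\]
after replacing $\mathfrak q$ by its opposite if necessary.

Restrict a cochain to $\mathfrak q$, evaluate at $1\in U(\mathfrak g)$, project to $E^\vee/\mathfrak uE^\vee$, and contract with a generator of $\bigwedge^{\rm top}\mathfrak u$. This is a map of complexes
\[
C^\bullet(\mathfrak g,K^\flat;X)\longrightarrow C^{\bullet-q_m-S}(\mathfrak l,K^\flat;V^\vee),
\]
and it is a quasi-isomorphism by Shapiro's lemma and Kostant's theorem. Filter both sides by the degree in $\mathfrak p$. On the left,
\[
E_1^{a,b}=H^b(\mathfrak k,K^\flat;\textstyle\bigwedge^a\mathfrak p^*\otimes X)=\Hom_K(\bigwedge^a\mathfrak p,\Gamma^bX).
\]
This vanishes for $b\neq S$, and the row $b=S$ is the $(\mathfrak g,K)$-complex of $\Gamma^SX$ \cite[Chapter III]{KV}. On the right, the first page is the complex itself. The map of first pages is therefore a quasi-isomorphism. Its description shows that it is homogeneous for the Hodge bigrading and compatible with invariant forms.
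\end{proof}

Let $P$ be the Siegel parabolic subgroup of $U_m$. For $P_0\subset Q\subset P$, let $I_Q\subset I^-$ be the subrepresentation induced from the product of twisted Speh representations on the Levi subgroup of $Q$. For instance, $I_P=\Ind(\sigma_m|\det|^{-m/2})$. The next lemma is a change of polarization in the sense of Matumoto \cite{Mat}.

\begin{lemma}\label{L:transfer}
There is an isomorphism $\cL(\ind_{Q^\flat}\1)\cong I_{Q,\infty}$ over $\Qb$. Up to scalars, these isomorphisms are compatible with the inclusions as $Q$ varies.
\end{lemma}

\begin{proof}
Both sides have $\cR_{m,\infty}$ as their unique irreducible submodule, and it occurs in them once. So any non-zero map between two such modules is injective and unique up to a scalar. This gives the second assertion.

Twist both inducing characters along a line of unramified characters, with a regular rational direction and parameter $s$. We obtain two families over the local ring of $\Qb[s]$ at $s=0$, whose $K$-isotypic components are free of finite rank. For a sufficiently general transcendental $s\in\sqrt{-1}\,\R$, both members are irreducible (see \cite{Ren}) and have the same Langlands data. The families are thus isomorphic over $\Qb(s)$, and in particular they have the same $K$-types.

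By Nakayama's lemma the first family is generated by finitely many $K$-types. After multiplication by a power of $s$, the isomorphism therefore specializes to a non-zero map at $s=0$. This map is injective, hence bijective.
\end{proof}

\subsection{Transgression of Chern forms}

Let $t\in H^{q_m}(\cR_{m,\infty})$ be the image of $1$ under Lemma \ref{L:complex}. More generally, write $\alpha t$ for the image of an invariant form $\alpha$ of $U_m^\flat$. Let $\Omega_j$ be the curvature of the homogeneous hermitian bundle attached to the standard representation of the first factor of $\U(m)\times\U(m)$ in the $j$-th copy of $\U(m,m)$. Put
\[
\omega_s^{(j)}=\tr(\Omega_j^s),\qquad p_s^{(j)}=\bigl(\sqrt{-1}/2\pi\bigr)^s\,\omega_s^{(j)} .
\]
The forms $\omega_s^{(j)}$ are algebraic.

Kostant's theorem identifies $H^{q_m+\bullet}(I_{P,\infty})$ with $H^{b_m+\bullet}(\sigma_{m,\infty})$, which contains $\Lambda_m$. By Lemmas \ref{L:complex} and \ref{L:transfer}, the class $t$ maps to a non-zero algebraic multiple of $1\in\Lambda_m$.

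\begin{prop}\label{P:CS}
Let $m=k$. For $j\in J$ there are algebraic cochains $\eta_j\in F^{p_0+k}$ and $\eta_j'\in\overline F^{\,p_0'+k}$ in $C^{q_k+2k-1}(I_{P,\infty})$ with
\[
d\eta_j=d\eta_j'=\omega_k^{(j)}t ,
\]
such that the classes of the $\eta_j-\eta_j'$ form an algebraic basis of $\fa_k$.
\end{prop}

\begin{proof}
First consider a single group $\U(k,k)$. Here the computation is classical; compare \cite[\S\,1]{BL}. The complex $C^\bullet(\ind_{P^\flat}\1)$ consists of the $P^\flat$-invariant forms on the tube domain. Its cohomology is computed by restriction to the imaginary cone.

Our bundle has a holomorphic frame on which $P^\flat$ acts by constant matrices. Its Gram matrix $h$ is the imaginary part of the point, up to transposition and inversion. The Chern connection is $d+\theta$ with $\theta=h^{-1}\partial h$. Let $\Omega_u$ be the curvature of $d+u\theta$, and put
\[
\eta=k\int_0^1\tr(\theta\,\Omega_u^{k-1})\,du,\qquad\eta'=(-1)^k\,\overline\eta .
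\]
These forms are invariant and algebraic, and $d\eta=d\eta'=\tr(\Omega^k)$. Since $\theta$ and $\Omega_u$ lie in $F^1$, we have $\eta\in F^k$ and $\eta'\in\overline F^k$.

On the cone, $\theta=\frac12\vartheta$ and $\Omega_u=\frac14(u^2-2u)\vartheta^2$, where $\vartheta=h^{-1}dh$. So $\eta$ restricts to $c\cdot x_k$ with $c\in\Q^\times$. As $\overline{x_k}=(-1)^{k-1}x_k$, the class of $\eta-\eta'$ is $2c\cdot x_k$.

Apply this to each factor of $U_k^\flat$, and transport the forms by Lemmas \ref{L:complex} and \ref{L:transfer}. It remains to identify the span of the resulting classes. Let $Q\subset P$ have Levi subgroup $G_1\times G_{k-1}$. The $x_k^{(j)}$ form a basis of the kernel of $\Delta_{1,k-1}$ in degree $2k-1$. Hence the transported classes form a basis of the kernel of
\[
H^{q_k+2k-1}(I_{P,\infty})\longrightarrow H^{q_k+2k-1}(I_{Q,\infty}).
\]
This map is induced by the constant term of $\sigma_k$, so its kernel is $\fa_k$ by Proposition \ref{P:GL}.
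\end{proof}

\section{Rational structures}\label{S:rational}

\subsection{Eisenstein contributions}

Let $S_G$ be the adelic locally symmetric space of $G$, taken modulo the connected split center. Let $\fm$ be the maximal ideal attached to $\sigma_m$ or $\cR_m$ in the spherical Hecke algebra away from a large finite set of places. Levels are hyperspecial outside this set.

By Franke \cite[Theorems 14 and 18]{Fra}, $H^\bullet(S_G,E)\otimes\C$ is computed by automorphic forms. These have a filtration whose graded pieces are built from $\Ind_Q^G(\tau\otimes{\rm Sym})$. Here $\tau$ is a discrete representation of the Levi subgroup, twisted by an exponent in the closed positive chamber, and ${\rm Sym}$ is the symmetric algebra accounting for derivatives of Eisenstein series.

\begin{lemma}\label{L:Franke}
After localization at $\fm$, the following hold.
\begin{itemize}
\item[(1)] The discrete part is $\sigma_m$ for $G_m$, and it has parameter $\itPi\boxtimes[2m]$ for $U_m$. In every other piece $Q$ is proper and contains $P_0$. The general linear factors of $\tau$ are the twisted Speh representations attached to consecutive segments of $\lambda$. The unitary factor, if there is one, has parameter $\itPi\boxtimes[2m']$.
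\item[(2)] For $G_k$, the pieces with $Q$ proper have no cohomology in degrees $\leq b_k+2k-1$. For $U_k$, they have none in degrees $\leq q_k+2k+2$.
\end{itemize}
\end{lemma}

\begin{proof}
The isobaric representation attached to $\fm$ is a sum of distinct twists of $\itPi$. So (1) follows from \cite[Theorem 4.4]{JS} and the classifications in \cite{MW89} and \cite{Mok}. The exponent of $\tau$ then lies in the open chamber.

For (2), write $Q=MN$, and let $\delta(H)$ be the dimension of a real group $H$ modulo a maximal compact subgroup. The cohomology of the piece is that of $\tau_\infty$, shifted by the number of roots in ${\rm Lie}(N)_\C$ which are positive on the infinitesimal character.

On each block of $M$, the coordinates of the infinitesimal character form clusters of equal size around the $a_{v,i}$ or their negatives. Half of the roots joining different clusters are positive. The roots within a cluster number $\dim N^\flat$, and they are all positive. The shift is therefore $\frac12(\dim N+\dim N^\flat)$.

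By \cite{VZ} and (\ref{E:gap}), the cohomology of $\tau_\infty$ starts in degree at least $\frac12(\delta(M(\R))-\delta(M^\flat))$. The total degree is thus at least
\[
\tfrac12\bigl(\delta(G(\R))-\delta(G^\flat)\bigr)+\dim N^\flat ,
\]
and the first term is $b_k$ or $q_k$. For $G_k$ we have $\dim N^\flat\geq2r(k-1)>2k-1$. For $U_k$ we have $\dim N^\flat\geq r\min(4k-3,k^2)\geq4k>2k+2$.
\end{proof}

\subsection{Rationality of constant terms}

Let $G$ be a product of groups $G_m$. Let $C_G$ be the complex of smooth $G(\A_f)$-modules over $\Qb$ computing $H^\bullet(S_G,E)$. Let $W_G$ be the one computing middle weighted cohomology \cite{GHM}. There are natural maps over $\Qb$ from compactly supported cochains to $W_G$, and from $W_G$ to $C_G$.

By Nair \cite{Nai}, building on \cite{Fra}, $W_G\otimes\C$ is computed by the almost square-integrable automorphic forms, compatibly with these maps. By Lemma \ref{L:Franke}-(1), for $G=G_m$ we get
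\[
H^{b_m+\bullet}(W_G)_\fm\otimes\C=\Lambda_m\otimes\sigma_{m,f}.
\]
We call $x\in\Lambda_m$ rational if $x\otimes\phi$ is rational for all algebraic $\phi\in\sigma_{m,f}$.

\begin{prop}\label{P:coproduct}
The elements $1\in\Lambda_m$ for $m\leq2k$, and the maps $\Delta_{l,m}$ for $l+m\leq2k$, are rational.
\end{prop}

\begin{proof}
Let $G=G_{l+m}$, $M=G_l\times G_m$, $\sigma=\sigma_{l+m}$, and $\tau=\sigma_l|\det|^{-m/2}\otimes\sigma_m|\det|^{l/2}$. We localize all complexes at the ideals of $\sigma$ and $\tau$. Restriction to the Borel--Serre face of $M$, followed by projection to a Kostant component, gives a morphism over $\Qb$
\[
f:W_G\longrightarrow\Ind C_M .
\]
Over $\C$ it is given by the constant term, so it factors through $\Ind W_M$. We show that this factorization is unique and defined over $\Qb$.

Let $Z$ be the cone of $W_M\to C_M$. By Lemma \ref{L:Franke}-(1), $Z\otimes\C$ is a bounded complex whose terms are unions of successive extensions of properly induced representations $T$. Let $w$ be a finite place of $\K$ where $\itPi$ is unramified. We claim that
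\begin{align}\label{E:Hom}
\Hom_{G_w}(\sigma_w,\Ind T_w)=0 .
\end{align}
The representation $\sigma_w$ is induced from $n$ unitary characters of $\GL_{l+m}(\K_w)$. By the geometric lemma, its Jacquet module for $M$ has pieces indexed by $(l_1,\dots,l_n)$ with $\sum l_i=nl$. The central exponent of such a piece on $G_l$ is $-\frac12\sum l_i(l+m-l_i)$. By strict concavity this equals the exponent of $T_w$ only when all $l_i=l$, and that piece is $\tau_w$.

On the other hand, $T_w$ is a quotient of the standard module of $\tau_w$. It is different from $\tau_w$, since it has more Iwahori-fixed vectors. As $\tau_w$ occurs once and is the unique irreducible quotient, it is not a subrepresentation of $T_w$. Frobenius reciprocity gives (\ref{E:Hom}).

Take a finite set $S$ of such places, put $G_S=\prod_{w\in S}G_w$, and fix a level away from $S$. Each $\sigma_w$ has a finite resolution by finitely generated projective smooth modules. The K\"unneth formula and (\ref{E:Hom}) then give
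\[
{\rm Ext}^i_{G_S}(\sigma_S,\Ind T_S)=0\qquad(i<|S|).
\]
The cohomology of $W_G$ consists of finitely many copies of $\sigma_S$. The degrees occurring in $W_G$ and $Z$ are bounded independently of $S$. Hence, for $|S|$ large,
\[
\Hom(W_G,\Ind Z)=\Hom(W_G,\Ind Z[-1])=0
\]
in the derived category of smooth $G_S$-modules. This holds over $\C$, and therefore over $\Qb$, because these groups commute with extension of scalars. So $f$ factors uniquely through $\Ind W_M$ over either field.

Passing to cohomology, we find that the constant term map $\Lambda_{l+m}\to\Lambda_l\otimes\Lambda_m$ is rational. By Proposition \ref{P:GL}, so is $\Delta_{l,m}$. The element $1\in\Lambda_1$ is rational by our normalization. Since $\Delta_{l,m}(1)=1\otimes1$, the same follows for all $m$ by induction.
\end{proof}

\subsection{Determinants}

By Proposition \ref{P:coproduct}, the projections $\Lambda_{m'}\to\Lambda_m$ for $m\leq m'\leq2k$ are rational. For $m\leq k$, the map $\Delta_{m,m}$ factors through $\Lambda_{2m}\to\Lambda_m$ and induces the usual comultiplication of the exterior algebra $\Lambda_m$. This comultiplication is therefore rational. Its primitive elements of degree $2s-1$ form the space $\fa_s$. So $\fa_s$ is a rational subspace, and its rational structure is independent of $m$.

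Let $D_s\in\C^\times/\Qb^\times$ be the determinant of a rational basis of $\fa_s$ with respect to an algebraic basis. The iterated reduced comultiplication maps the top line of $\Lambda_m$ injectively to the antisymmetric tensors on $\fa_1\oplus\cdots\oplus\fa_m$. It follows that
\begin{align}\label{E:top}
D_1\cdots D_m\cdot(\text{an algebraic generator of the top line of }\Lambda_m)\ \text{ is rational.}
\end{align}

In the next lemma, rationality for $U_1$ refers to the intersection cohomology of the Baily--Borel compactification. For every $U_m$ this is computed by the discrete spectrum (\cite{Loo88}, \cite{SS}, \cite{BC}).

\begin{lemma}\label{L:top}
Let $(G,\Sigma)$ be $(G_m,\sigma_m)$ with $m\leq k$, or $(U_1,\cR_1)$ with $m=1$. Then $\rho(G)D_1^m$ times an algebraic generator of the top cohomology of $\Sigma_\infty$ is rational.
\end{lemma}

\begin{proof}
Consider the cohomology of the face of $P_0$, in the Kostant component corresponding to $I^+$. Let $x\neq0$ be a rational class in it which comes from the top cohomology of $\itPi^{\otimes m}$. The rational and algebraic structures on the cohomology of a nilmanifold agree. So by (\ref{E:top}) for $\Lambda_1$, the class $x$ is represented by $D_1^m$ times an algebraic cochain with values in $I^+$.

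Let $H=(H_1,\dots,H_a)$ be the coordinates $\log|\det|$ on the Levi subgroup, taken modulo the center of $G$. Let $f$ be a compactly supported smooth function on $\R^a$ of integral $1$. The pseudo-Eisenstein series
\[
\Psi=\sum_{\gamma\in P_0(\Q)\backslash G(\Q)}\gamma^*\bigl(f(H)\,dH_1\wedge\cdots\wedge dH_a\wedge x\bigr)
\]
is a closed, rapidly decreasing form. By unfolding, its pairing with any class $y\in H^\bullet(S_G,E^\vee)$ is the pairing of the cuspidal class $x$ with the restriction of $y$ to the face. Hence $\Psi$ defines a rational class with compact support.

The $\fm$-part of its image in weighted or intersection cohomology is the projection of $\Psi$ to the discrete spectrum. By Langlands' spectral decomposition (\cite{MW89}, \cite{MW95}), this projection is a non-zero rational multiple of
\[
\Res(dH_1\wedge\cdots\wedge dH_a\wedge x).
\]
By Lemma \ref{L:residue}, this is $\rho(G)D_1^m$ times an algebraic class.

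By Proposition \ref{P:GL} and Lemma \ref{L:transfer} for $\itPi^\vee$, the lowest class of $\Sigma^\vee$ has non-zero restriction to the face. We may choose $x$ to pair non-trivially with this restriction. Then our class is non-zero and of top degree.
\end{proof}

Comparing Lemma \ref{L:top} with (\ref{E:top}) gives $D_1\cdots D_m\sim\rho(G_m)D_1^m$. Dividing the case $m=k$ by the case $m=k-1$, we obtain
\begin{align}\label{E:Dk}
D_k\sim\pi^{dn^2(k-1)}\,\frac{L_*(1)}{L(k)}\,D_1 .
\end{align}

\section{Mixed motives from unitary Shimura varieties}\label{S:mixed}

\subsection{The adjoint motive}\label{SS:motive}

Let $Y_m$ be the Shimura variety of $U_m$, for the datum $z\mapsto{\rm diag}((z/\overline z)\1_{nm},\1_{nm})$ at each $v\in\Phi$. The local system $E$ is a variation of Hodge structure of weight $0$ with coefficients in $\Qb$. It is of geometric origin, the datum being of PEL type up to a central twist. Put
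\[
\sH^i_m=\Hom_{U_m(\A_f)}\bigl(\cR_{m,f},\,IH^i(Y_m^*,E)\bigr),
\]
where $Y_m^*$ is the Baily--Borel compactification.

The parameter $\itPi\boxtimes[2m]$ is simple. By Mok's multiplicity formula \cite{Mok} and local multiplicity one \cite{Moe}, each member of its archimedean packet occurs exactly once with $\cR_{m,f}$. By \cite{AMR}, these members are the cohomological representations with Levi subgroups
\[
\prod_{j\in J}\U(e_j,2m-e_j),\qquad \sum_{i=1}^n e_{v,i}=nm\quad(v\in\Phi).
\]
The cohomology of such a member is that of the corresponding product of Grassmannians, shifted by $q_m+\sum_j(e_j-m)^2$ \cite{VZ}. Its Hodge types $(p,p')$ satisfy
\[
p-p'=p_0-p_0'\pm2\sum_j(e_j-m)a_j ,
\]
with a fixed sign \cite[\S\,9]{Art}. The member with all $e_j=m$ is $\cR_{m,\infty}$. All degrees which occur have the parity of $q_m$.

In particular $\sH_m^{q_m}$ is the line spanned by $t$. The restriction of $t$ to the Siegel boundary is an algebraic multiple of $1\in\Lambda_m$. For $m=1$ and $m=k$ this restriction is non-zero, by cuspidality and by Lemma \ref{L:Franke}-(2) respectively. It is rational by Proposition \ref{P:coproduct}. Hence $t$ is rational.

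Let $\mathcal E$ be the sum over $v\in\Phi$ of the automorphic bundles attached to the standard representation of the first factor $\U(nm)$. The rational class $p_s=s!\,{\rm ch}_s(\mathcal E)\in H^{2s}(Y_m,\Q)$ acts on $H^\bullet(\cR_{m,\infty})$ as $\sum_jp_s^{(j)}$. Up to a rational factor, $p_1$ is the Lefschetz class of $Y_m^*$.

\begin{prop}\label{P:Dk}
We have
\[
D_k^{-1}\sim\pi^{d\,(3n(n+1)/2-kn^2)}\,\frac{L(k)}{L^-(1)L^+(2)} .
\]
\end{prop}

\begin{proof}
For $m=1$, the top class $p_1^rt=r!\,(\prod_jp_1^{(j)})\,t$ is rational, and it is $\pi^{-r}$ times an algebraic class. By Lemma \ref{L:top}, $\rho(U_1)D_1\sim\pi^{-r}$. Substitute this in (\ref{E:Dk}) and use $L_*(1)=L_*^+(1)L^-(1)$.
\end{proof}

From now on $m=k$, and we write $Y$, $\sH^i$, $\cR$ and $q$ without the index. By Lemma \ref{L:Franke}-(2),
\begin{align}\label{E:stable}
IH^i(Y^*,E)_\fm=H^i(Y,E)_\fm\quad(i\leq q+2k+2),\qquad H^{q+2k-1}(Y,E)_\fm=0 .
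\end{align}
The second statement follows from the first by parity.

The space $\sH^{q+2}\otimes\C$ has a basis consisting of the $r$ classes $p_1^{(j)}t$, together with one class for each $v$ and each ordered pair $i\neq l$. The latter comes from the member with $e_{v,i}=k+1$ and $e_{v,l}=k-1$. We define
\[
\sA=\Hom(\sH^{q+2},\sH^q),
\]
with its Hodge types shifted by $(1,1)$. It has the rank and the Hodge types stated in the introduction. The basis $(\varepsilon_j)$ of $\sA^{0,0}$ is defined by
\[
\varepsilon_j(p_1^{(j')}t)=\delta_{jj'}\,t .
\]
The classes $p_1^{(j)}$ add up to the rational class $p_1$. They play the role of the projectors onto the Hodge lines of the motive of $\itPi$, which add up to the identity.

We put $\sA(k)=(2\pi\sqrt{-1})^k\sA\subset\sA\otimes\C$. Given an extension $\xi$ of $\Qb(0)$ by $\sA(k)$, choose lifts $x\in F^0$ and $x'\in\overline F^0$ of $1$. Beilinson's regulator is
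\[
\reg\xi=\tfrac12(x-x')\in(\sA\otimes\C)/(F^k+\overline F^k)=\sA^{0,0},
\]
where the last equality follows from (\ref{E:gap}).

\subsection{A Lefschetz operator}

The transgression of Proposition \ref{P:CS} takes place in degree $q+2k$, where the cohomology is in general larger than $\sA$. The following lemma brings $\sH^{q+2}$ into that degree.

\begin{lemma}\label{L:Lefschetz}
There is a morphism of Hodge structures $u:\sH^{q+2}\to\sH^{q+2k}$ of bidegree $(k-1,k-1)$, defined over $\Qb$, such that $u(p_1^{(j)}t)=p_k^{(j)}t$ for all $j\in J$.
\end{lemma}

\begin{proof}
By hard Lefschetz, $p_1$ belongs to a unique $\mathfrak{sl}_2$-triple on $\sH^\bullet$ whose semisimple element is the centered degree. Its lowering operator $f$ is a rational morphism of bidegree $(-1,-1)$. By (\ref{E:stable}), the commutator $y=fp_2-p_2f$ is a rational morphism $\sH^i\to\sH^{i+2}$ of bidegree $(1,1)$ for $i\leq q+2k-2$.

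We compute $y$ on $H^\bullet(\cR_\infty)$. By the theory of Schur functions, this space is the tensor product over $j\in J$ of copies of $\bigwedge^k(\C[x]/x^{2k})$. The class $t$ is the product of the vectors $1\wedge x\wedge\cdots\wedge x^{k-1}$. The class $p_s^{(j)}$ acts on the $j$-th factor as the derivation induced by multiplication by $x^s$. By uniqueness, $f$ is the derivation induced on all factors by $x^a\mapsto a(2k-a)x^{a-1}$. Hence $y$ is induced by
\[
x^a\longmapsto4(k-1-a)\,x^{a+1}.
\]
It follows that $yt=0$ and $[y,p_s^{(j)}]=-4s\,p_{s+1}^{(j)}$. We may therefore take $u=y^{k-1}/((-4)^{k-1}(k-1)!)$.
\end{proof}

\subsection{Construction of the extensions}\label{SS:ext}

Fix a non-zero algebraic vector $\phi\in\cR_f$ and a neat level which fixes it. Evaluation at $\phi$ embeds $\sH^i$ in $H^i(Y,E)_\fm$ for $i\leq q+2k$. Let $\partial$ be the intersection of $Y$ with a small neighborhood of the zero-dimensional cusps of $Y^*$. By \cite{Sai} and (\ref{E:stable}), there is an exact sequence of mixed Hodge structures
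\begin{align}\label{E:LES}
0\to H^{q+2k-1}(\partial,E)_\fm\to H^{q+2k}(Y,\partial;E)_\fm\to H^{q+2k}(Y,E)_\fm\to H^{q+2k}(\partial,E)_\fm .
\end{align}
By the theorem of Burgos and Wildeshaus \cite{BuW} (see also \cite{HZ}), we have a decomposition of mixed Hodge structures
\[
H^i(\partial,E)=\bigoplus_{a+b=i}\ind_{P(\A_f)}^{U_k(\A_f)}H^a\bigl(S_{G_k},H^b(\mathfrak n,E)\bigr),
\]
where $\mathfrak n$ is the Lie algebra of the unipotent radical of $P$. Each Kostant component has a single Hodge type $(p,p')$, read off from the action of the center of $G_k$. The difference $p-p'$ depends only on the central character of $E$. The component containing the restriction of $t$ has type $(p_0,p_0')$. By Lemma \ref{L:Franke}-(2), it contains $\fa_k\otimes\phi$ as a rational subspace.

The last map in (\ref{E:LES}) vanishes on $u(\sH^{q+2})$. Indeed, it vanishes on the Hodge components with $p-p'\neq p_0-p_0'$. The remaining component is spanned by the classes $p_k^{(j)}t$, whose constant terms are exact by Proposition \ref{P:CS}. We can therefore pull back (\ref{E:LES}) by $u$ to a short exact sequence.

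Choose morphisms of Hodge structures
\[
\ell_1,\dots,\ell_r:H^{q+2k-1}(\partial,E)_\fm\longrightarrow\sH^q=\Qb\, t
\]
whose restrictions to $\fa_k\otimes\phi$ are dual to a rational basis. They exist because $\fa_k\otimes\phi$ lies in a direct summand of the same Hodge type as $t$. Pushing out by $\ell_i$ gives an extension
\[
0\longrightarrow\sH^q\longrightarrow X_i\longrightarrow\sH^{q+2}(1-k)\longrightarrow0 .
\]
We define $\xi_i=\Hom(X_i,\sH^q)$. It is an extension of $\Qb(0)$ by $\sA(k)$.

\begin{lemma}\label{L:lifts}
The class $\omega_k^{(j)}t\otimes\phi$ has lifts to $F^{p_0+k}$ and to $\overline F^{\,p_0'+k}$ in $H^{q+2k}(Y,\partial;E)\otimes\C$ whose difference is, up to a fixed sign, the image of $(\eta_j-\eta_j')\otimes\phi$.
\end{lemma}

\begin{proof}
Let $\omega$ be the automorphic differential form $\omega_k^{(j)}t\otimes\phi$, and $\omega_P$ its constant term. The cochains $\eta_j\otimes\phi$ and $\eta_j'\otimes\phi$ define forms $\eta$ and $\eta'$ on $\partial$ with $d\eta=d\eta'=\omega_P$.

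Choose a smooth toroidal compactification with normal crossing boundary $B\cup B'$. Here $B$ is the preimage of the zero-dimensional cusps, which we may assume to be a divisor, and $B'$ is the union of the other components. Let $\kappa$ be a smooth function on the compactification, equal to $1$ near $B$ and supported in the neighborhood which defines $\partial$. Put
\[
\widetilde\omega=\omega-d(\kappa\eta).
\]
This is a closed form in $F^{p_0+k}$. In logarithmic frames and the canonical extension of $E$, it has logarithmic growth along the boundary.

Near $B$ it equals $\omega-\omega_P$. By \cite[I.2.10]{MW95}, this decreases faster than every power of the arithmetic minimum of the imaginary part on the tube domain, with a fixed order of growth in the other directions. The components of $B$ correspond to positive definite rays. So this minimum is bounded below by a multiple of $|\log|z||$, where $z$ is a local equation of $B$. Hence $\widetilde\omega$ decreases along $B$ faster than every power of $|\log|z||$.

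The group $H^\bullet(Y,\partial;E)$ is dual, as a mixed Hodge structure, to the cohomology of $E^\vee$ relative to $B'$. The latter, with its Hodge filtration, is computed by smooth logarithmic forms with values in the canonical extension twisted by $\mathcal O(-B')$. By the estimates above, $\widetilde\omega$ can be integrated against such forms, and Stokes' formula has no boundary terms. So $\widetilde\omega$ defines a class in $H^{q+2k}(Y,\partial;E)\otimes\C$.

Pairing with compactly supported forms shows that this class lifts the class of $\omega$. For reasons of type it annihilates $F^{\dim Y-p_0-k+1}$, so it lies in $F^{p_0+k}$. In the same way $\omega-d(\kappa\eta')$ defines a lift in $\overline F^{\,p_0'+k}$. The difference of the two forms is $d(\kappa(\eta'-\eta))$, which represents the coboundary of $\eta'-\eta$.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}

Let $x\in F^0$ and $x'\in\overline F^0$ be lifts of $1$ in $\xi_i\otimes\C$. They are retractions $X_i\otimes\C\to\C t$, and they annihilate $F^{p_0+k}$ and $\overline F^{\,p_0'+k}$ respectively. If $b$ and $b'$ are lifts of $p_1^{(j)}t$ to these two subspaces, then
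\[
(x-x')(p_1^{(j)}t)=x(b)-x'(b)=b'-b .
\]
By Lemma \ref{L:Lefschetz}, $u(p_1^{(j)}t)=(\sqrt{-1}/2\pi)^k\,\omega_k^{(j)}t$. By Lemma \ref{L:lifts}, we thus have
\[
b'-b=\pm\bigl(\sqrt{-1}/2\pi\bigr)^k\,\ell_i\bigl((\eta_j-\eta_j')\otimes\phi\bigr).
\]
The power of $2\pi$ is cancelled by the factor $(2\pi\sqrt{-1})^k$ in the definition of $\sA(k)$. Identifying $\C t$ with $\C$, we obtain
\[
\reg\xi_i=\pm\frac12\sum_{j\in J}\ell_i\bigl((\eta_j-\eta_j')\otimes\phi\bigr)\,\varepsilon_j .
\]
By Proposition \ref{P:CS}, the classes $\eta_j-\eta_j'$ form an algebraic basis of $\fa_k$. The $\ell_i$ are dual to a rational basis. Therefore
\[
\det(\reg\xi_1,\dots,\reg\xi_r)\sim D_k^{-1},
\]
and the theorem follows from Proposition \ref{P:Dk}. \qed

\end{document}
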